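# Optimal estimates for the $\bar\partial$-Neumann problem on intersections of strictly pseudoconvex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a transversal intersection of strictly pseudoconvex domains, the $\bar\partial$-Neumann operator was known to gain half a derivative. We prove that it gains a full derivative, both on $L^2$ and in Ehsani's weighted Sobolev spaces of every order. This holds for all such domains in $\mathbb C^2$, and in $\mathbb C^n$ when the corners are generic. For generic corners we also prove conormal regularity and exact Sobolev regularity of the Bergman projection. The gain and the weight exponents are optimal.

## 1. Introduction

Let $n\ge2$ and $\Omega=\Omega_1\cap\dots\cap\Omega_m$. Each $\Omega_j\Subset\mathbb C^n$ is smooth and strictly pseudoconvex, with a defining function $\rho_j$ that is strictly plurisubharmonic near $\overline{\Omega}_j$. We assume *transversality*: at each $z\in\partial\Omega$, the $d\rho_j(z)$ with $\rho_j(z)=0$ are linearly independent over $\mathbb R$. The point $z$ is *generic* if the corresponding $\partial\rho_j(z)$ are independent over $\mathbb C$. If every boundary point is generic, $\Omega$ has *generic corners*.

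The *faces* are the sets $\partial\Omega_j\cap\partial\Omega$, and $\Sigma$ is the set of points lying on at least two faces. Put
$$\delta=\operatorname{dist}(\cdot,\partial\Omega),\qquad \sigma=\min\{1,\operatorname{dist}(\cdot,\Sigma)\}.$$
On $\overline\Omega$ we have $\delta\approx\min_j|\rho_j|$ and, if $m\geq2$, $\sigma\approx\min_{i<j}(|\rho_i|+|\rho_j|)$.

Fix any smooth Hermitian metric on $\mathbb C^n$. Let $N=N_q$ be the $\bar\partial$-Neumann operator on $(p,q)$-forms, $1\le q\le n$, and let $P$ be the Bergman projection. We write $\|\cdot\|$ for the $L^2$ norm, $\nabla u$ for all first derivatives of the coefficients of $u$, and $\overline\nabla u$ for their $\bar z$-derivatives. For integers $s\ge 0$, define
$$\|f\|_{V^s_\kappa}=\sum_{k=0}^s\|\sigma^{\kappa k}\nabla^kf\|,\qquad 
\|f\|_{W^{\alpha,s}(\varrho,\kappa)}=\sum_{k=0}^s\|\varrho^{\kappa k}f\|_{H^{\alpha+k}}.$$
The second norm is that of [E]. The *conormal space* $H^k_b\supset H^k$ consists of the $f$ that remain in $L^2$ after applying up to $k$ smooth vector fields tangent to all faces.

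### Previous results

Henkin–Iordan–Kohn [HIK] and Michel–Shaw [MS1] proved subelliptic estimates on these domains; see also Straube [S]. The best unweighted gain known to us is $N:L^2\to H^{1/2}$, from [MS1].

Ehsani [E, Main Theorem and Theorem 10.1] treats $(0,1)$-forms with $n=m=2$, generic corners, and a metric making $\partial\rho_1,\partial\rho_2$ orthonormal near the corner. His estimate is
$$\|Nf\|_{W^{1/2,s}(\varrho,2)}\lesssim\sum_{j=1}^2\|f\|_{W^{0,s}(\rho_j,2)},\qquad \varrho\in\{\rho_1,\rho_2,\rho_1\rho_2\}.\tag{1.1}$$

Barrett–Vassiliadou [BV] showed that Sobolev regularity of $P$ can fail at the non-generic points of an intersection of two balls. For generic corners, Chakrabarti–Verma [CV] verified Condition R, that is, $P(C^\infty(\overline\Omega))\subset C^\infty(\overline\Omega)$, for certain products and circular domains. They raised the problem of establishing it more generally.

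### New results

**Theorem A.** Let $s\ge0$ be an integer and $\kappa\ge2$.

1. Suppose $q\ge n-1$, which is automatic in $\mathbb C^2$, or suppose $\Omega$ has generic corners. Then $N:L^2\to H^1$ is bounded, and
$$\|\nabla Nf\|_{V^s_\kappa}\lesssim\|f\|_{V^s_\kappa}.$$
2. Without either assumption, $\sum_{k\le s}\|\sigma^{\kappa k+1}\nabla^{k+1}Nf\|\lesssim\|f\|_{V^s_\kappa}$.

**Theorem B.** Suppose $\Omega$ has generic corners. For every integer $k\ge0$:

1. $\|\nabla Nf\|_{H^k_b}\lesssim\|f\|_{H^k_b}$.
2. $\|\nabla Nf\|_{V^k_1}\lesssim\|f\|_{H^k}$.
3. $\|Ph\|_{H^k}\lesssim\|h\|_{H^k_b}$. In particular, $P$ preserves $H^k$ and $\Omega$ satisfies Condition R.
4. $\|\bar\partial^*Nf\|_{H^{k+1/2}}\lesssim\|f\|_{H^k}$ for $\bar\partial$-closed $(p,1)$-forms $f$.

**Corollary.** Let $m=2$ and let $\varrho$ be as in (1.1). Then (1.1) holds for all $n,p,q$, with no genericity assumption. In the cases of Theorem A(1), it improves to
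$$\|Nf\|_{W^{1,s}(\varrho,2)}\lesssim\sum_{j=1}^2\|f\|_{W^{0,s}(\rho_j,2)}.$$
For generic corners one also has $\|Nf\|_{W^{1,s}(\varrho,1)}\lesssim\|f\|_{H^s}$.

The next theorem shows that the gain of one derivative, the exponent $2$ in Theorem A, and the exponent $1$ in Theorem B(2) cannot be improved.

**Theorem C.**

1. If $q\le n-1$ and $\varepsilon>0$, then $N$ is not bounded from $H^s(\Omega)$ to $H^{s+1+\varepsilon}$ near any point of $\partial\Omega\setminus\Sigma$.
2. Suppose exactly two faces meet at some generic point, $(p,q)=(0,1)$, and $1\le\kappa<2$. Then $N$ is not bounded on $V^s_\kappa$ for large $s$.
3. Suppose exactly two faces meet at some point, and either they are orthogonal there or the metric is Euclidean. Then there is a $(0,n-1)$-form $f\in C^\infty(\overline\Omega)$ such that, for each $0\le\kappa<1$, $Nf\notin V^s_\kappa$ for large $s$.

We leave open whether $N:L^2\to H^1$ when $q\le n-2$ and the corners are not generic.

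Twisting the basic identity by a plurisubharmonic defining function, as in §2, is an idea of Berndtsson [B]. The ellipticity of the top-degree problem, used in §3, was applied to compactness on intersections in [AS]. Section 4 adapts the commutator method of Kohn–Nirenberg [KN] to derivatives along a corner. Theorem B(3) is a corner analogue of the smoothing property in [HM].

## 2. Two basic inequalities

Put $\mathcal D=\operatorname{Dom}\bar\partial\cap\operatorname{Dom}\bar\partial^*$, $Du=(\bar\partial u,\bar\partial^*u)$, and $Q(u,\phi)=(Du,D\phi)$. We use the following standard facts [Hö, CS].

- $\|u\|\lesssim\|Du\|$ on $\mathcal D$, and $u=Nf$ is characterized by $Q(u,\phi)=(f,\phi)$ for all $\phi\in\mathcal D$.
- Test forms are dense in $\operatorname{Dom}\bar\partial^*$ in its graph norm. On a Lipschitz domain, forms smooth up to the boundary are dense in $\operatorname{Dom}\bar\partial$. On a smooth domain, the smooth elements of $\mathcal D$ are dense in $\mathcal D$.
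- $\|\phi\|_{H^1}\lesssim\|D\phi\|$ for $\phi\in H^1_0$.

At a boundary point where exactly $\rho_1,\dots,\rho_l$ vanish, a *chart* means smooth coordinates $(y,x)\in\mathbb R^l\times\mathbb R^{2n-l}$ with $y_j=-\rho_j$. Locally, $\Omega=\{y_1,\dots,y_l>0\}$.

For real $\varphi$, let $\iota_\varphi$ be the pointwise adjoint of $\bar\partial\varphi\wedge$. Let $\mathcal L_\varphi(u)$ be the usual quadratic form induced on $(p,q)$-forms by the complex Hessian of $\varphi$. It satisfies
$$\mathcal L_{\chi\circ\varphi}(u)=\chi'\mathcal L_\varphi(u)+\chi''|\iota_\varphi u|^2.$$

We need the Morrey–Kohn–Hörmander formula for a Hermitian metric [MM, Theorem 1.4.21], applied to the bundle $\Lambda^{p,0}$ with weight $e^{-\varphi}$. Let $\Omega'\Subset\Omega$ be smooth with defining function $r'$, let $\varphi\in C^\infty(\overline{\Omega'})$, and let $u\in\mathcal D(\Omega')$ be smooth. With $\bar\partial^*_\varphi=\bar\partial^*+\iota_\varphi$, the formula gives
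$$\begin{aligned}\int_{\Omega'}\big(|\bar\partial u|^2+|\bar\partial_\varphi^*u|^2\big)e^{-\varphi}\ge{}&\int_{\Omega'}\big(c|\overline\nabla u|^2+\mathcal L_\varphi(u)-C|u|^2-C|u||\bar\partial^*_\varphi u|\big)e^{-\varphi}\\&+\int_{\partial\Omega'}\mathcal L_{r'}(u)\,e^{-\varphi}\frac{dS}{|dr'|}.\end{aligned}\tag{2.1}$$
The error terms come from the curvature and torsion of the metric. Thus $c,C>0$ are independent of $\Omega'$ and $\varphi$.

**Lemma 1.** For $u\in\mathcal D$,
$$\|\overline\nabla u\|+\|\delta^{1/2}\nabla u\|+\|u\|_{H^{1/2}}+\|\sigma^{-1/2}u\|\lesssim\|Du\|.\tag{2.2}$$
Moreover, there are a Lipschitz function $\tau\approx\delta$ and a constant $\mu>0$ such that, if also $\bar\partial u=0$, then $\tau u\in H^1_0$ and
$$\|u\|^2+\|\tau u\|_{H^1}^2\lesssim\operatorname{Re}Q(u,\tau u)+\mu(u,\tau u).\tag{2.3}$$

Estimate (2.2) is essentially that of [MS1]. We include its proof because our metric is arbitrary.

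*Proof.* Let $r=-(\sum_j|\rho_j|^{-1})^{-1}$, so that $-r\approx\delta$. We have
$$dr=\sum_j(r/\rho_j)^2d\rho_j,\qquad \tfrac1m\le\sum_j(r/\rho_j)^2\le1,$$
and $r$ is a convex function of $(\rho_1,\dots,\rho_m)$. Hence $|dr|\lesssim1$ and $r$ is uniformly strictly plurisubharmonic.

Take $\Omega'=\{r<-\epsilon\}$, where $-\epsilon$ is a regular value, and put $r'=r+\epsilon$. We first consider smooth $u\in\mathcal D(\Omega')$. All constants will be independent of $\epsilon$.

With $\varphi=0$, (2.1) bounds $\|\overline\nabla u\|^2+\int_{\partial\Omega'}|u|^2$ by $C(\|Du\|^2+\|u\|^2)$. For a smooth function $g$, Euclidean integration by parts gives
$$\int_{\Omega'}\big(|r'||g_{z_j}|^2+r_{z_j\bar z_j}|g|^2\big)=\int_{\Omega'}\big(|r'||g_{\bar z_j}|^2-2\operatorname{Re}(r_{z_j}g_{\bar z_j}\bar g)\big)+\int_{\partial\Omega'}|r_{z_j}|^2|g|^2\frac{dS}{|\nabla r|}.$$
Applying this to the coefficients of $u$, we obtain on $\Omega'$
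$$\|\overline\nabla u\|+\||r'|^{1/2}\nabla u\|\lesssim\|Du\|+\|u\|.\tag{2.4}$$

Next put $\tau=(1-e^{ar})/a$ with $a>0$, and write $v=\bar\partial^*u$. For $\varphi=-\log\tau$,
$$\bar\partial_\varphi^*u=v-\tau^{-1}\iota_\tau u,\qquad \tau\mathcal L_\varphi(u)=\mathcal L_{-\tau}(u)+\tau^{-1}|\iota_\tau u|^2.$$
The terms $\tau^{-1}|\iota_\tau u|^2$ cancel in (2.1). Drop the boundary and gradient terms, and add $\int\tau|v|^2$ to both sides. This gives
$$\begin{aligned}I&:=\int_{\Omega'}\big(\tau|\bar\partial u|^2+2\operatorname{Re}\langle v,\tau v-\iota_\tau u\rangle\big)\\&\ge\int_{\Omega'}\Big(\tau|v|^2+\mathcal L_{-\tau}(u)-C|u|\big(\tau|u|+\tau|v|+|\iota_\tau u|\big)\Big).\end{aligned}$$
Fix $a$ so large that
$$\mathcal L_{-\tau}(u)-C|u||\iota_\tau u|=e^{ar}\big(\mathcal L_r(u)+a|\iota_ru|^2-C|u||\iota_ru|\big)\ge c'|u|^2$$
with $c'>0$. Then, for a suitable $\mu$,
$$I\ge\int_{\Omega'}\big(\tfrac12\tau|v|^2+c'|u|^2-2\mu\tau|u|^2\big).\tag{2.5}$$
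By density, (2.4) and (2.5) hold on all of $\mathcal D(\Omega')$.

Now let $u\in\mathcal D(\Omega)$. Choose test forms $\phi_\nu\to u$ in the graph norm of $\bar\partial^*$, and domains $\Omega'_\nu\nearrow\Omega$ as above containing their supports. Let $\Pi_\nu$ be the orthogonal projection onto $\ker\bar\partial$ on $\Omega_\nu'$, and set
$$u_\nu=u+\Pi_\nu(\phi_\nu-u)=\phi_\nu-(1-\Pi_\nu)(\phi_\nu-u).$$
Since $(\ker\bar\partial)^\perp\subset\ker\bar\partial^*$, we have $u_\nu\in\mathcal D(\Omega'_\nu)$, with
$$\bar\partial u_\nu=\bar\partial u,\qquad\bar\partial^*u_\nu=\bar\partial^*\phi_\nu,\qquad\|u_\nu-u\|_{\Omega_\nu'}\le\|\phi_\nu-u\|.$$
Therefore (2.5) passes to the limit on $\Omega$. So does (2.4), by weak lower semicontinuity. This bounds the first two terms in (2.2).

If $g$ is compactly supported in a chart, apply the trace theorem at $t=0$ to $g(y_1+t,\dots,y_l+t,x)$, $t>0$. The result is
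$$\|g\|_{H^{1/2}}\lesssim\|\delta^{1/2}\nabla g\|+\|g\|.\tag{2.6}$$
This bounds the third term. The fourth follows by reflection and the inequality $\||y|^{-1/2}g\|_{L^2(\mathbb R^2)}\lesssim\|g\|_{H^{1/2}(\mathbb R^2)}$ of [He], applied in each pair of variables $(y_i,y_j)$.

Finally, $\tau u\in H^1$ and $\tau u/\delta\in L^2$, so $\tau u\in H^1_0$. If $\bar\partial u=0$, then on $\Omega$ we have $I=2\operatorname{Re}Q(u,\tau u)$ and
$$\|\tau u\|_{H^1}\lesssim\|D(\tau u)\|\lesssim\|\tau^{1/2}v\|+\|u\|.$$
Thus (2.5) gives (2.3). ∎

## 3. The $H^1$ estimate for arbitrary corners

**Proposition 2.** If $q\ge n-1$, then $N_q:L^2\to H^1$ is bounded.

*Proof.* In degree $n$ we have $\mathcal D=H^1_0$. The principal part of $\Box$ is a constant multiple of that of the Laplace–Beltrami operator. So each coefficient of $N_nf$, cut off in a chart, is an $H^1_0$ function on a box with Laplace–Beltrami image in $L^2$.

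Kadlec's theorem [G, Theorem 3.2.1.2] says that on a bounded convex domain, if $\psi\in H^1_0$ and $\operatorname{div}(a\nabla\psi)\in L^2$ with $a$ real, symmetric, uniformly positive and Lipschitz, then $\psi\in H^2$. Hence $N_n:L^2\to H^2$ is bounded.

Now let $q=n-1$. If $\beta\in L^2$ is $\bar\partial$-closed, so is $u=(\Box+\mu)^{-1}\beta$. Writing $H^{-1}=(H^1_0)^*$, we get from (2.3)
$$\|u\|^2+\|\tau u\|^2_{H^1}\lesssim\operatorname{Re}(\beta,\tau u)\le\|\beta\|_{H^{-1}}\|\tau u\|_{H^1}.$$
Thus $\|(\Box+\mu)^{-1}\beta\|\lesssim\|\beta\|_{H^{-1}}$.

For $w=Nf$ and every closed $\beta$, it follows that
$$|(\beta,w)|=\big|\big((\Box+\mu)^{-1}\beta,\,f+\mu w\big)\big|\lesssim\|\beta\|_{H^{-1}}\|f\|.$$
By the Hahn–Banach theorem, there is $\tilde w\in H^1_0$ with $\|\tilde w\|_{H^1}\lesssim\|f\|$ and $w-\tilde w\perp\ker\bar\partial$. Consequently
$$w=\tilde w+\bar\partial^*N_n\bar\partial(w-\tilde w).$$
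Since $\|\bar\partial(w-\tilde w)\|\lesssim\|f\|$, the $H^2$ bound for $N_n$ gives $\|w\|_{H^1}\lesssim\|f\|$. ∎

## 4. A tangential estimate at generic points

Work in a chart at a generic point, and put $T_i=\partial/\partial x_i$. Genericity provides smooth $(0,1)$ vector fields $\bar L_j$ with $\bar L_jy_k=\delta_{jk}$. Therefore
$$\partial_{y_j}=\bar L_j+\sum_i a_{ji}T_i\tag{4.1}$$
with smooth complex coefficients.

Complete $\omega_j=\partial\rho_j$, $j\le l$, to a frame of $(1,0)$-forms. Represent $u$ by its components $u_{IK}=\langle u,dz_I\wedge\bar\omega_K\rangle$, and let scalar operators act on these components. The boundary conditions $\iota_{\rho_j}u=0$ become
$$u_{IK}=0\quad\text{on }\{y_j=0\}\quad\text{whenever }j\in K,\ j\le l.\tag{4.2}$$
After multiplying $Du$ and the data by smooth invertible matrices, we may take all inner products to be the flat ones in $(y,x)$. We extend all coefficients smoothly, with compact support, beyond the part of the chart in use.

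Let $\mathcal H$ be the space of forms that are locally $H^1$ up to the boundary in the chart and satisfy (4.2). By Green's formula, compactly supported elements of $\mathcal H$ belong to $\mathcal D$.

Conversely, let $w\in\mathcal D$ have compact support in the chart. By (2.2) and (4.1), $\partial_yw\in L^2_yH_x^{-1}$. So $w$ has traces on the faces, with values in $H_x^{-1}$, and Green's formula against smooth forms gives (4.2). It follows that a scalar operator that is smoothing in $x$, followed by a cutoff, maps $w$ into $\mathcal H\cap\mathcal D$.

Set $\Lambda=(1-\Delta_x)^{1/2}$ and $|w|_s=\|\Lambda^sw\|$. Fix a real cutoff $\chi$ in the chart. All cutoffs $\zeta$ below are real and supported in a fixed compact set near which $\chi=1$. Write $\zeta_\gamma=\partial^\gamma\zeta$.

**Lemma 3.** Suppose $u\in\mathcal D$, $f,g\in L^2$, and
$$Q(u,\phi)=(f,\phi)+(g,D\phi)\qquad(\phi\in\mathcal D).$$
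Put $b_s(\zeta)=|\zeta u|_{s+1/2}+|\zeta Du|_s+|\zeta\overline\nabla u|_s$. For $s=\frac12,1,\frac32,\dots$,
$$b_s(\zeta)\lesssim|\zeta f|_{s-1/2}+|\zeta g|_s+\sum_{|\gamma|\le1}\Big(|\zeta_\gamma g|_{s-1/2}+b_{s-1/2}(\zeta_\gamma)\Big).\tag{4.3}$$
The constant is independent of $\zeta$, and the left side is finite whenever the right side is.

*Proof.* Denote the right side by $R$, and put $E_s(w)=|w|_{s+1/2}+|Dw|_s+|\overline\nabla w|_s$. Lemma 1 gives
$$E_0(\phi)\lesssim\|D\phi\|\tag{4.4}$$
for $\phi\in\mathcal D$ supported in $\operatorname{supp}\chi$. The form $w=\zeta u$ satisfies
$$Q(w,\phi)=(F,\phi)+(G,D\phi),\qquad F=\zeta f+[D,\zeta]^*(g-Du),\quad G=\zeta g+[D,\zeta]u.\tag{4.5}$$
We have $|F|_{s-1/2}+|G|_s+E_{s-1/2}(w)\lesssim R$ and $b_s(\zeta)\lesssim E_s(w)+R$. So it suffices to show $E_s(w)\lesssim R$.

Let $A=\chi\Lambda^s\psi(\epsilon\Lambda)\chi$, where $\psi\in C_c^\infty(\mathbb R)$ is real and equals $1$ near $0$. This operator is symmetric, smoothing in $x$, and tangential of order $s$ uniformly in $\epsilon$. In particular, $Aw,A^2w\in\mathcal D$.

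The commutator of $A$ with a smooth function has tangential order $s-1$. Eliminating $\partial_y$ by (4.1), we obtain for each real $a$, uniformly in $\epsilon$,
$$|[D,A]\phi|_a+|[\overline\nabla,A]\phi|_a\lesssim|\phi|_{a+s}+|\overline\nabla\phi|_{a+s-1}.\tag{4.6}$$

Testing (4.5) with $A^2w$ gives
$$\|DAw\|^2=(AF,Aw)+(AG+[D,A]w,\,DAw)+(G-Dw,\,[D,A]Aw).$$
Each term is $O(R\,E_0(Aw))$:

- The first is at most $|AF|_{-1/2}|Aw|_{1/2}$.
- For the second, use (4.6) with $a=0$ and $\phi=w$.
- For the third, use $|G-Dw|_{s-1/2}\lesssim R$ and (4.6) with $a=\frac12-s$ and $\phi=Aw$.

By (4.4), $E_0(Aw)\lesssim R$. Another use of (4.6) gives
$$|Aw|_{1/2}+\|ADw\|+\|A\overline\nabla w\|\lesssim R.$$
On forms supported where $\chi=1$, the operator $A$ differs from $\Lambda^s\psi(\epsilon\Lambda)$ by an operator uniformly of order $s-1$. Letting $\epsilon\to0$ and using Fatou's lemma gives $E_s(w)\lesssim R$. ∎

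We also record an algebraic consequence of ellipticity. Let $\partial'$ denote derivatives in the variables other than $y_1$. Solving $\Box u=f$ for $\partial_{y_1}^2u$ and differentiating shows:

**(E)** Each derivative of $u$ of order at most $k+1$ is a smooth linear combination of $\partial'^\alpha u$ and $\partial'^\alpha\nabla u$ with $|\alpha|\le k$, and of derivatives of $f$ of order at most $k-1$.

## 5. Proof of Theorem B

Interior regularity is standard, so we work in boundary charts. For $u=Nf$, we have $b_0(\zeta)\lesssim\|f\|$ by Lemma 1. Iterating Lemma 3 gives, for each fixed $\zeta$,
$$b_{k+1/2}(\zeta)\lesssim\|f\|_{H^k_b}.\tag{5.1}$$
By (4.1), $T^\alpha u\in\mathcal H$ for $|\alpha|\le k$. Taking $k=0$ proves that **$N:L^2\to H^1$ is bounded when the corners are generic.**

**Part (1).** The commuting fields $T_i$ and $Y_j=y_j\partial_{y_j}$ generate all fields tangent to the faces. Call a product of them a *word*. By the closed graph theorem, it suffices to show $Zu\in\mathcal H$ for each word $Z$ of length at most $k$.

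By (4.1) and (4.4), the form
$$\tilde Q(w,\phi)=Q(w,\phi)+\sum_i(T_iw,T_i\phi)$$
is $H^1$-coercive on compactly supported elements of $\mathcal H$. Suppose $w\in\mathcal H$ satisfies
$$\tilde Q(w,\phi)=\sum_{|\gamma|\le1}(F_\gamma,\partial^\gamma\phi)\tag{5.2}$$
for all such $\phi$. Let $X$ be one of the $T_i,Y_j$, and suppose $F_\gamma,XF_\gamma\in L^2_{\rm loc}$.

The flow of $X$ preserves the orthant and (4.2). The difference quotients of $w$ along this flow are bounded in $L^2_{\rm loc}$. By a change of variables, they solve equations of the form (5.2) with data bounded in $L^2_{\rm loc}$. Testing with a squared cutoff times the quotient bounds them in $H^1_{\rm loc}$. Hence $Xw\in\mathcal H$, and $Xw$ solves (5.2) with data that are smooth combinations of $XF_\gamma,F_\gamma,w,\nabla w$.

Now $u$ satisfies (5.2) with data $f$ and $T_iu$. We induct on the length of $Z$ and, for fixed length, on the number of factors $Y_j$. Words with no such factor were treated above.

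Write $Z=Y_jZ'$, and apply the preceding paragraph one factor at a time. The data for $Z'u$ are combinations of

- $Z''f$ and $Z''T_iu$, for subwords $Z''$ of $Z'$;
- $Z''u$ and $Z''\nabla u$, for proper subwords $Z''$ of $Z'$.

At every stage, these data remain in $L^2_{\rm loc}$ after the next factor is applied. For $Z''T_iu$, the reason is that $Z''T_i$ is no longer than $Z$ and has fewer factors $Y_j$, so $Z''T_iu\in\mathcal H$. For the other terms it follows from $f\in H^k_b$ or from the induction on length. Thus $Zu\in\mathcal H$.

**Part (2).** By symmetry, consider the part of a chart where $y_1=\min_jy_j$. There $\sigma\lesssim y_j$ for $j\ge2$. Since $y_j^a\partial_{y_j}^a$ is a polynomial of degree $a$ in $Y_j$, part (1) bounds the $L^2$ norms of $\sigma^k\partial'^\alpha u$ and $\sigma^k\partial'^\alpha\nabla u$ on this region for $|\alpha|\le k$. Now apply (E).

**Part (3).** Let $u\in\mathcal D$ be the $(0,1)$-form with $Q(u,\phi)=(h,\bar\partial^*\phi)$ for all $\phi\in\mathcal D$. Testing with the component of $u$ orthogonal to $\ker\bar\partial$ gives $\bar\partial u=0$. Testing with test forms then shows that $h-\bar\partial^*u$ is holomorphic. Hence $Ph=h-\bar\partial^*u$.

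Lemma 3, with $f=0$ and $g=(0,h)$, gives $b_k(\zeta)\lesssim\|h\|_{H^k_b}$. Therefore $|\zeta Ph|_k\lesssim\|h\|_{H^k_b}$. By (4.1) and induction, for any function $v$,
$$\nabla^kv\ \text{ is a smooth combination of }\ T^\alpha v\ \ (|\alpha|\le k)\ \text{ and }\ \nabla^i\overline\nabla v\ \ (i<k).\tag{5.3}$$
Since $\overline\nabla Ph=0$, this proves (3).

**Part (4).** Put $v=\bar\partial^*Nf$, so that $\bar\partial v=f$. By (5.1) and (5.3), $v\in H^k$. By (5.1) and (4.1), $w=T^\alpha(\zeta v)$ satisfies
$$|w|_{1/2}+|\partial_yw|_{-1/2}\lesssim\|f\|_{H^k}\qquad(|\alpha|\le k).$$
Reflect $w$ evenly in each $y_j$. For the frequencies $(\eta,\xi)$ dual to $(y,x)$, we have $|\eta|\le\langle\xi\rangle+|\eta|^2/\langle\xi\rangle$. Hence $\|w\|_{H^{1/2}}\lesssim\|f\|_{H^k}$. Applying (5.3) to $\zeta v$ proves (4). ∎

## 6. Proof of Theorem A and the Corollary

Let $u=Nf$. By a Whitney covering argument, we can cover $\Omega$ by balls $B$ of radius $t=t_B\le1$ such that $\sigma\approx t$ on $2B$, the balls $2B$ have bounded overlap, and each ball is of one of two types:

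- *interior*: $4B\subset\Omega$;
- *boundary*: $B$ is centered on a face, $4B\cap\Omega=4B\cap\Omega_j$ for some $j$, and $4B$ lies in one of a fixed finite family of charts for $\Omega_j$.

Every point of the smooth boundary $\partial\Omega_j$ is generic. For a boundary ball and $\zeta$ supported in $2B$, the form $\zeta u$ belongs to $\mathcal D(\Omega_j)$ and satisfies (4.5) on $\Omega_j$. Thus (4.3) and (4.4) hold with constants independent of $B$.

Norms over balls will mean norms over their intersections with $\Omega$. Put
$$U=\|\nabla u\|_{2B}+t^{-1/2}\|u\|_{2B},\qquad M_k=\sum_{i\le k}t^{2i}\|\nabla^if\|_{2B}.$$

**Lemma 4.** Uniformly in $B$,
$$t\|\nabla u\|_B\lesssim\big\|\,|f|+|Du|+|\overline\nabla u|+\delta^{1/2}|\nabla u|+\sigma^{-1/2}|u|\,\big\|_{2B},\tag{6.1}$$
$$t^{2k}\|\nabla^{k+1}u\|_B\lesssim M_k+U.\tag{6.2}$$

*Proof.* On interior balls $\delta\approx t$, so (6.1) is immediate, and (6.2) follows from the rescaled interior elliptic estimate.

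Let $B$ be a boundary ball. Call a real $\eta\in C_c^\infty(2B)$ a *bump* if $|\partial^\gamma\eta|\le C_\gamma t^{-|\gamma|}$ with constants independent of $B$. Then $t^{|\gamma|}\partial^\gamma\eta$ is also a bump.

By (2.6), $b_0(\eta)$ is bounded by the right side of (6.1) for every bump $\eta$. Applying (4.3) with $s=\frac12$ to a bump equal to $1$ on $B$, and using (4.1), proves (6.1).

Estimate (6.2) is trivial for $k=0$, so let $k\ge1$ and $M_k<\infty$. We first prove
$$b_1(\eta)\lesssim t^{-1}(M_1+U).\tag{6.3}$$
Lemma 3 shows that $b_{3/2}(\eta)<\infty$ for all cutoffs in $2B$. So $T_iu\in\mathcal H$ there. For $T=T_i$ and $\phi\in\mathcal H$ compactly supported in $2B$, we have
$$(TDu,D\phi)=(Tf,\phi)-(Du,[T,D]\phi).\tag{6.4}$$
To see this, mollify $\phi$ in $x$, test the equation with $T\phi$, and pass to the limit.

Take $\phi=\eta^2Tu$ and put $S=\sum_i\|\eta T_iDu\|$. Then
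$$D\phi=\eta^2TDu+\eta e,\qquad\|e\|_{2B}\lesssim t^{-1}U.$$
By (4.4), $\|\overline\nabla\phi\|\lesssim S+t^{-1}U$. By (4.1), $[T,D]\phi$ is a smooth combination of $\phi$, $\overline\nabla\phi$ and the $T_i\phi$. Integrating the $T_i$ terms by parts gives
$$|(Du,[T,D]\phi)|\lesssim U(S+t^{-1}U).$$
Summing (6.4) over $T$, we obtain
$$S^2\lesssim t^{-1}SU+t^{-1}U^2+t^{-2}M_1U.$$
Hence $S\lesssim t^{-1}(M_1+U)$. By (4.4), $E_0(\eta T_iu)$ has the same bound.

For any bump $\eta'$ we also have
$$|\eta'u|_{1/2}\le t^{1/2}|\eta'u|_1+t^{-1/2}\|\eta'u\|\lesssim U.$$
Leibniz' rule now gives $b_1(\eta)\lesssim\sum_iE_0(\eta T_iu)+t^{-1}U$, which proves (6.3).

By Leibniz' rule and interpolation, $|\eta f|_a\lesssim t^{-2a}M_k$ for $0\le a\le k$. Starting from (6.3) and using (4.3), induction in steps of $\frac12$ gives
$$b_s(\eta)\lesssim t^{1-2s}(M_k+U),\qquad 1\le s\le k+\tfrac12.$$
Take $s=k+\frac12$ and $\eta=1$ on $B$. Then (4.1) and (E) give (6.2). ∎

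*Proof of Theorem A.* Squaring and summing (6.1), and using Lemma 1, gives $\|\sigma\nabla u\|\lesssim\|f\|$.

For $a\in\{0,1\}$, multiply (6.2) by $t^{(\kappa-2)k+a}$, square, and sum. Since $(\kappa-2)k+2i\ge\kappa i$ for $i\le k$, we get
$$\|\sigma^{\kappa k+a}\nabla^{k+1}u\|\lesssim\|f\|_{V^k_\kappa}+\|\sigma^a\nabla u\|+\|\sigma^{-1/2}u\|.$$
The last term is $O(\|f\|)$ by Lemma 1. Taking $a=1$ proves part (2). Under the assumptions of part (1), Proposition 2 or §5 gives $\|\nabla u\|\lesssim\|f\|$, and we take $a=0$. ∎

*Proof of the Corollary.* Leibniz' rule gives
$$|\rho_j^{2k}\nabla^kf|\lesssim|\nabla^k(\rho_j^{2k}f)|+\sum_{i<k}|\rho_j^{2i}\nabla^if|.$$
Since $\sigma\approx|\rho_1|+|\rho_2|$, induction yields $\|f\|_{V_2^s}\lesssim\sum_j\|f\|_{W^{0,s}(\rho_j,2)}$.

Next, $|\varrho|\lesssim\sigma$, and $\kappa k-a\ge\kappa(b-1)$ whenever $\kappa\geq1$, $b\ge1$ and $a+b\le k+1$. So Leibniz' rule also gives
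$$\|u\|_{W^{1,s}(\varrho,\kappa)}\lesssim\|u\|+\|\nabla u\|_{V^s_\kappa},\qquad\kappa=1,2.$$
Theorems A(1) and B(2) now give the two $W^{1,s}$ estimates.

To prove (1.1) in general, we use
$$\|g\|_{H^{1/2}}\lesssim\|\sigma\nabla g\|+\|\sigma^{-1}g\|.$$
This follows from the trace theorem applied to $\psi(t/\sigma(z)^2)g(z)$ on $\mathbb R_+\times\Omega$, with $\psi$ as in §4. Let $g$ be a derivative of $\varrho^{2k}u$ of order at most $k$, where $k\ge1$. The right side is then at most a constant times
$$\|u\|+\sum_{b=1}^{k+1}\|\sigma^{2b-1}\nabla^bu\|,$$
which Theorem A(2) controls. The term $k=0$ is controlled by Lemma 1. ∎

## 7. Proof of Theorem C

Let $z_0\in\partial\Omega_1\cap\partial\Omega$. By [F], there is a function $\Phi$, holomorphic near $\overline\Omega_1$, such that
$$\Phi(z_0)=0,\qquad\operatorname{Re}\Phi\le-c|z-z_0|^2\ \text{ on }\overline\Omega_1,$$
and $d\Phi(z_0)$ is a nonzero multiple of $\partial\rho_1(z_0)$. Put $h=e^{\lambda\Phi}$, with $\lambda\to\infty$.

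**Part (1).** This is the classical obstruction at smooth boundary points. Let $z_0\notin\Sigma$. Choose a smooth form $\alpha_0$ supported near $z_0$, with $\iota_{\rho_1}\alpha_0=0$ and $\alpha_0(z_0)\ne0$. Then
$$\alpha=\alpha_0-\rho_1|\bar\partial\rho_1|^{-2}\iota_{\rho_1}\bar\partial\alpha_0$$
satisfies both $\bar\partial$-Neumann boundary conditions.

Since $h$ is holomorphic, $u=h\alpha$ satisfies them too, and $\Box u=h(\alpha'+\lambda\alpha'')$ with fixed smooth forms $\alpha',\alpha''$. Hence $\|\Box u\|_{H^s}\lesssim\lambda^{s+1}\|h\|$.

The densities $|h|^2/\|h\|^2$ concentrate at $z_0$, so $\|u\|\approx\|h\|$ and $\|u\|_{H^1}\approx\lambda\|h\|$. Interpolation gives $\|u\|_{H^{s+1+\varepsilon}}\gtrsim\lambda^{s+1+\varepsilon}\|h\|$. This proves (1).

**Part (2).** Let $z_0$ be the given point, lying on faces $1$ and $2$. Suppose $N$ is bounded on $V_\kappa^{k+1}$.

Let $\eta\ge0$ be a standard bump of height one on a ball whose radius, distance to $z_0$, and distance to $\partial\Omega$ are all comparable to $1/\lambda$. Since $\kappa\ge1$, the forms $\eta h$ and $\bar\partial(\eta h)$ are bounded in $V_\kappa^{k+1}$, uniformly in $\lambda$. So the holomorphic function
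$$K=P(\eta h)=\eta h-\bar\partial^*N\bar\partial(\eta h)$$
satisfies
$$\|K\|+\sum_{j\le k}\|\sigma^{\kappa(j+1)}\nabla^jK\|\lesssim1,\qquad (K,h)=(\eta h,h)\gtrsim\lambda^{-2n}.\tag{7.1}$$

Up to an exponentially small error, $(K,h)=\int K\bar h\theta\,dy\,dx$. Here $\theta$ is the volume density times a fixed cutoff with small support that equals $1$ near $z_0$.

We have $\bar L_2K=0$, $\bar L_2y_1=0$ and $\bar L_2y_2=1$. Let $\bar L_2^t$ be the transpose of $\bar L_2$, and put $J=2k+2$. Integrating by parts $J$ times gives
$$\int K\bar h\theta=\frac1{J!}\int K\,y_2^J\,(\bar L_2^t)^J(\bar h\theta).$$
The boundary terms at $y_2=\epsilon$ contain a factor $\epsilon$. They vanish along a sequence $\epsilon\to0$, because $K\in L^1$.

Call a family $a=a_\lambda$ supported in $\operatorname{supp}\theta$ an *amplitude* if
$$|\partial^\gamma a|\le C_\gamma\lambda^{|\gamma|/2}(1+\lambda^{1/2}|z-z_0|)^{C_\gamma}\quad\text{for all }\gamma.$$
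Since $\bar L_2\bar\Phi(z_0)=0$, we have $(\bar L_2^t)^J(\bar h\theta)=\lambda^{J/2}a\bar h$ for an amplitude $a$.

By (4.1), some $T=T_i$ satisfies $T\bar\Phi(z_0)\ne0$. Integrate by parts $k$ more times, using $\bar h=(\lambda T\bar\Phi)^{-1}T\bar h$. With amplitudes $a_j$, this gives
$$\int K\bar h\theta=\sum_{j\le k}\lambda^{-(k+j)/2}\int(T^jK)\,(\lambda^{1/2}y_2)^Ja_j\bar h.$$
The Gaussian decay of $h$ and the bound $y_2\lesssim\sigma\le|z-z_0|$ imply
$$(\lambda^{1/2}y_2)^J|a_jh|\lesssim(\lambda^{1/2}\sigma)^{\kappa(j+1)}.$$
The first bound in (7.1) therefore yields $|(K,h)|\lesssim\lambda^{1-k(2-\kappa)/2}$. For large $k$, this contradicts the second bound.

**Part (3).** Since $\sigma\gtrsim\delta$, repeated use of Hardy's inequality gives $V^s_\kappa\subset H^{s-\lceil\kappa s\rceil}$. So it suffices to show that $N_{n-1}$ does not preserve $C^\infty(\overline\Omega)$.

Suppose it does. Every $(0,n)$-form in $C^\infty(\overline\Omega)$ is $\bar\partial$ of a form in $C^\infty(\overline\Omega)$, and $N_n\bar\partial=\bar\partial N_{n-1}$. Thus $N_n$ also preserves $C^\infty(\overline\Omega)$.

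Near the given point $z_0$, a smooth element of $H^1_0$ has the form $\rho_1\rho_2a$ with $a$ smooth. For each $k$, the map
$$a\longmapsto\Box(\rho_1\rho_2a)$$
induces an endomorphism of the finite-dimensional space of $k$-jets at $z_0$. By our assumption it is surjective, and hence injective.

If the faces are orthogonal at $z_0$, this map vanishes on $0$-jets, a contradiction.

If the metric is Euclidean, $N_n$ is a constant multiple of the Dirichlet Green operator. Take the Green potential of a nonzero, nonnegative test function supported near $z_0$ inside $\Omega$. It is positive and harmonic in $\Omega$ sufficiently close to $z_0$. Injectivity on all jets forces it to vanish to infinite order at $z_0$. But Harnack's inequality in an interior cone bounds it below by a power of $|z-z_0|$ along the axis. This is again a contradiction. ∎
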